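\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\hfill$\sharp$\medskip}

\title{The Factor of IID Threshold of the Free Ising Model\\
on Unimodular Transitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we determine the temperatures at which the free Ising measure on
a Cayley graph, or on any unimodular quasi-transitive graph, is a factor of iid,
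with the exception of a single critical value. The threshold is the inverse
temperature $\beta_2$ at which the two-point function ceases to be a bounded
operator on $\ell^2$. Below $\beta_2$ we obtain the factor map from a compactness
argument on Wiener space, and we approximate it by local rules with exponentially
small error. We then prove a reverse Simon inequality between two temperatures.
It implies that above $\beta_2$ the free measure lies at $\bar d$-distance at
least $c(\beta-\beta_2)^2$ from every factor of iid. Among nonamenable graphs,
the threshold was previously known for regular trees.
\end{abstract}

\section{Introduction}

Factors of iid are the random fields that can be produced from independent labels
by a rule which treats all sites alike. They occur in ergodic theory, statistical
mechanics, combinatorics and distributed computing. Over the integers their
structure has been understood since the work of Ornstein \cite{orn}. On
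nonamenable graphs there is no comparable theory, and it can be hard to decide
whether a given Gibbs measure is such a factor; see \cite{lyons} and the
references therein. The basic test case is the ferromagnetic Ising model with free
boundary conditions, and this is the model that we study.

Let $G=(V,E)$ be an infinite connected graph with maximal degree $D<\infty$.
For $\beta>0$ and a finite subgraph $H$, put
\begin{equation}\label{ising}
\mu_{H,\beta}(\sigma)=\frac1{Z_{H,\beta}}
\exp\Big(\beta\sum_{xy\in E(H)}\sigma_x\sigma_y\Big),
\qquad \sigma\in\{-1,1\}^{V(H)},
\end{equation}
and let $\tau_{H,\beta}(x,y)$ be the mean of $\sigma_x\sigma_y$ under
$\mu_{H,\beta}$. We identify a finite set $\Lambda\subset V$ with the subgraph it
induces. As $\Lambda\uparrow V$, the measures $\mu_{\Lambda,\beta}$ converge to
the $\Aut(G)$-invariant \emph{free Ising measure} $\mu_\beta$, and
$\tau_{\Lambda,\beta}$ increases to its two-point function $\tau_\beta$.
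Let $\Gamma$ be a closed subgroup of $\Aut(G)$. Our assumption on the symmetry is
the following.

\medskip
\noindent{\bf Condition (U)} {\it The group $\Gamma$ is unimodular and has
finitely many orbits on $V$.}
\medskip

This holds for every finitely generated group acting on any of its locally finite
Cayley graphs. Write $B_R(x)$ for the ball of radius $R$ about $x$.

\begin{defi}
A probability measure on $\{-1,1\}^V$ is a $\Gamma$-factor of iid if it is the
law of $\Phi(\xi)$, where $\xi=(\xi_x)_{x\in V}$ are iid with values in a standard
Borel space and $\Phi$ is a measurable map commuting with $\Gamma$. The map $\Phi$
is a local rule of radius $R$ if each coordinate $\Phi_x$ depends only on the
labels in $B_R(x)$.
\end{defi}

Let $\|\tau_\beta\|\in[1,\infty]$ be the norm of the matrix $\tau_\beta$ on
$\ell^2(V)$. It is nondecreasing in $\beta$. Set
\begin{equation}
\beta_2=\sup\{\beta>0:\ \|\tau_\beta\|<\infty\}.
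\end{equation}
This is the Ising analogue of Hutchcroft's threshold $p_{2\to2}$ for percolation
\cite{hut-l2}. We will prove, under Condition (U), that
\begin{center}
\emph{$\mu_\beta$ is a $\Gamma$-factor of iid for every $\beta<\beta_2$ and for no
$\beta>\beta_2$.}
\end{center}
Both statements come with quantitative bounds, and they are collected in Theorem
\ref{main}. We do not decide what happens at $\beta=\beta_2$.

For $\beta<\beta_2$ we combine the stochastic equation of Nam, Sly and Zhang
\cite{nsz} with the correlation inequality of Ding, Song and Sun \cite{dss} and a
compactness criterion on Wiener space. The main difficulty is the case
$\beta>\beta_2$. There the only information is that a matrix is unbounded, and from
it we must build a linear statistic of distant spins which predicts a given spin.
On a tree the sum over a sphere does this, by an explicit computation. On a
general graph we use the two-point function at a higher temperature as the weight.
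The variance of the resulting statistic is controlled by a new inequality, Theorem
\ref{reverse}, which holds on every graph of bounded degree.

The Ising measure with plus boundary conditions is a factor of iid at all
temperatures (\cite{adams}, \cite{hjl}). On an amenable transitive graph the free
measure is the average of the plus and minus measures \cite{raoufi}, so it is a
factor of iid exactly when the spontaneous magnetisation vanishes. On a nonamenable
graph the free measure can remain a factor of iid after uniqueness has been lost.
For the $k$-regular tree, Sly proved that it is not a factor when
$\tanh\beta>(k-1)^{-1/2}$ (see \cite[Section 3]{lyons}). Lyons \cite{lyons} asked
about the remaining range, and whether there is a single threshold at all. Nam, Sly
and Zhang \cite{nsz} constructed a factor for large $k$ and
$\tanh\beta\le c(k-1)^{-1/2}$. The recent preprint \cite{openai} settles the tree,
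with the sharp condition $\tanh\beta\le(k-1)^{-1/2}$. The question for nonamenable
graphs in general is discussed in \cite[Section 2]{hut-ising} and in \cite{ars}.
As far as we know, neither the location nor the existence of a threshold had been
established for hyperbolic tilings or for the product of a tree with $\mathbb Z^d$.
Both are covered by Theorem \ref{main}.

\section{Infinite Systems of Stochastic Integral Equations and Factors of IID}

We first recall the correlation inequalities used in this paper. For a finite graph
$H$ and $h\in[-\infty,\infty]^{V(H)}$, let $\langle\cdot\rangle_{H,h}$ be the
expectation under \eqref{ising} tilted by $\exp(\sum_xh_x\sigma_x)$. An infinite
value of $h_x$ pins the spin at $x$.

By the FKG inequality, increasing functions of $\sigma$ are positively correlated
for every $h$. By the Griffiths inequalities, when $h\ge0$ the mean of a product of
spins is nonnegative, and it does not decrease when $\beta$ is raised or edges are
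added. They also give $\tau_\beta(x,y)\tau_\beta(y,z)\le\tau_\beta(x,z)$. See
\cite[Chapter 3]{fv}. Ding, Song and Sun \cite[Theorem 1.1 and Corollary 1.3]{dss}
proved the upper bounds in
\begin{align}
0\le\langle\sigma_x\sigma_y\rangle_{H,h}
-\langle\sigma_x\rangle_{H,h}\langle\sigma_y\rangle_{H,h}
&\le\tau_{H,\beta}(x,y),\label{dss1}\\
0\le\langle\sigma_x\mid\sigma_y=1\rangle_{H,h}
-\langle\sigma_x\mid\sigma_y=-1\rangle_{H,h}
&\le2\tau_{H,\beta}(x,y),\label{dss2}
\end{align}
for fields of arbitrary signs, with $h_y$ finite in \eqref{dss2}. The lower bounds
are instances of FKG. Finally, Simon's inequality \cite{simon} states that if every
path from $x$ to $y$ meets a finite set $S$, then
\begin{equation}\label{simon}
\tau_\beta(x,y)\le\sum_{z\in S}\tau_\beta(x,z)\tau_\beta(z,y).
\end{equation}

From now on we write $\tau=\tau_\beta$. Powers and exponentials of $\tau$ are taken
in the sense of matrices. In this section no symmetry of $G$ is needed, and we
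assume only

\medskip
\noindent{\bf Condition (L)} {\it $\|\tau\|<\infty$.}
\medskip

This condition improves itself to exponential decay. The same phenomenon is known
for percolation \cite{hut-l2}.

\begin{thm}\label{decay}
Assume Condition (L) and put $\rho=1+(2\|\tau\|)^{-1}$. Then for all $x\in V$ and
$R,T\ge0$,
\[
\sum_{y\notin B_R(x)}\big(e^{T\tau}(x,y)\big)^2\le\rho^{-2R}e^{4T\|\tau\|}.
\]
\end{thm}
\pf Let $n=\dist(x,y)$ and $1\le r_1<\dots<r_k\le n$. Applying \eqref{simon}
successively to the spheres of these radii about $x$ gives
\[
\tau(x,y)\le\sum_{\substack{z_1,\dots,z_k\\ \dist(x,z_i)=r_i}}
\tau(x,z_1)\tau(z_1,z_2)\cdots\tau(z_k,y).
\]
Different choices of radii involve different terms of the matrix product
$\tau^{k+1}$. Hence $\binom nk\tau(x,y)\le\tau^{k+1}(x,y)$. Multiply by
$(\rho-1)^k$ and sum over $k\ge0$. The matrix $K(x,y)=\rho^{\dist(x,y)}\tau(x,y)$
is then bounded entrywise by $\sum_k(\rho-1)^k\tau^{k+1}$, so $\|K\|\le2\|\tau\|$.
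By the triangle inequality, $\rho^{\dist(x,y)}e^{T\tau}(x,y)\le e^{TK}(x,y)$, and
each row of $e^{TK}$ has $\ell^2$ norm at most $e^{T\|K\|}$. \epf

Let $W=(W_x)_{x\in V}$ be independent standard Brownian motions on the canonical
space $\Omega$, and write $W_S=(W_x)_{x\in S}$. We need a compactness criterion in
$L^2(\Omega)$. Criteria based on bounds for derivatives on Wiener space go back to
Da Prato, Malliavin and Nualart \cite{dmn}. They were applied to strong solutions
of stochastic differential equations in \cite{mp}, and to solutions equivariant
under time shifts of the noise in \cite{fzz}. The following elementary version is
enough for us.

\begin{thm}\label{compact}
Let $T>0$ and let $a\in\ell^2(V)$ be nonnegative. Let each functional $F_n$ depend
on finitely many of the paths $w_y\in C([0,T])$. Suppose that
$\sup_n\EE F_n(W)^2<\infty$ and
\begin{equation}\label{lip}
|F_n(w)-F_n(w')|\le\sum_ya_y\sup_{t\le T}|w_y(t)-w'_y(t)|.
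\end{equation}
Then $\{F_n(W)\}$ is relatively compact in $L^2(\Omega)$. Every $F$ in its closure
satisfies
\begin{equation}\label{tail}
\EE\big|F-\EE[F\mid W_S]\big|^2\le4T\sum_{y\notin S}a_y^2
\qquad\text{for all finite }S\subset V.
\end{equation}
\end{thm}
\pf If $W'_y$ is an independent copy of $W_y$, Doob's inequality gives
$\EE\sup_{t\le T}|W_y(t)-W_y'(t)|^2\le8T$. So \eqref{tail} holds for $F_n(W)$ by
the Efron--Stein inequality applied conditionally on $W_S$. It passes to limits in
$L^2(\Omega)$.

Fix a finite $S$ and let $G_n$ be obtained from $F_n$ by integrating out the paths
outside $S$. The $G_n$ are uniformly Lipschitz on the separable space
$C([0,T])^S$. Since $\EE|G_n(W_S)|$ is bounded, so is $G_n(0)$. A subsequence
therefore converges pointwise, and by dominated convergence it converges in
$L^2(\Omega)$. Thus $\{G_n(W_S)\}$ is relatively compact for every $S$. By
\eqref{tail}, $\{F_n(W)\}$ is totally bounded. \epf

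We can now construct the factor map.

\begin{thm}\label{exist}
Assume Condition (L). Then $\mu_\beta$ is the law of $\Phi(W)$ for a measurable map
$\Phi$ commuting with $\Aut(G)$. Moreover there are constants $c_1,c_2>0$ and local
rules $\Phi^R$ of radius $R$, commuting with $\Aut(G)$, such that
\begin{equation}\label{rate}
\PP\big(\Phi_x(W)\ne\Phi^R_x(W)\big)\le c_1e^{-c_2R}
\qquad\text{for all }x\in V,\ R\ge0.
\end{equation}
\end{thm}
\pf We divide the proof into four steps.

{\it Step 1}: Take finite sets $\Lambda_n\uparrow V$ and put
$m^n_x(h)=\langle\sigma_x\rangle_{\Lambda_n,h}$ for $h\in\mathbb R^{\Lambda_n}$.
By \eqref{dss1},
\begin{equation}\label{jac}
0\le\frac{\partial m^n_x}{\partial h_y}(h)\le\tau(x,y).
\end{equation}
So the system
\begin{equation}\label{finite}
u^n_x(t)=W_x(t)+\int_0^tm^n_x(u^n(s))\,ds,\qquad x\in\Lambda_n,
\end{equation}
has a unique solution for every continuous input. Its law is identified as in
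\cite[Section 2]{nsz}. Let $\tilde u(t)=t\tilde\sigma+\tilde W(t)$, where
$\tilde\sigma$ has law $\mu_{\Lambda_n,\beta}$ and $\tilde W$ is an independent
Brownian motion in $\mathbb R^{\Lambda_n}$. Suppose that each coordinate
$\tilde u_y$ is observed up to a time $t_y$. By the Cameron--Martin formula, the
conditional law of $\tilde\sigma$ is the Ising measure with field
$(\tilde u_y(t_y))_y$. In particular $\tilde u(t)-\int_0^tm^n(\tilde u(s))ds$ is a
martingale in the filtration of $\tilde u$, and by L\'evy's theorem it is a
Brownian motion. Hence $u^n$ has the law of $\tilde u$.

{\it Step 2}: Consider two inputs $w,w'$ in \eqref{finite}. Put
$\epsilon_y=\sup_{t\le T}|w_y(t)-w_y'(t)|$, and let $f_y(t)$ be the distance between
the $y$-coordinates of the two solutions. Extend both by zero off $\Lambda_n$. By
\eqref{jac}, $f(t)\le\epsilon+\int_0^t\tau f(s)\,ds$ coordinatewise for $t\le T$.
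Iterating gives $f(T)\le e^{T\tau}\epsilon$. So $u^n_x(T)$ satisfies \eqref{lip}
with
\begin{equation}\label{ay}
a_y=e^{T\tau}(x,y),
\end{equation}
which is square summable by Condition (L). Also $u_x^n-W_x$ vanishes at $0$ and is
$1$-Lipschitz in time. By Theorem \ref{compact} and a diagonal argument, along a
subsequence $u^n_x(t)\to u_x(t)$ in $L^2(\Omega)$ for all $x$ and $t$, where $u$
has continuous paths.

The process $u$ is a measurable function of $W$. By Step 1 it has the law of
$t\tilde\sigma+\tilde W(t)$, now with $\tilde\sigma$ of law $\mu_\beta$. Therefore
\[
\sigma_x:=\lim_{t\to\infty}u_x(t)/t
\]
exists almost surely, $\sigma$ has law $\mu_\beta$, and $\sigma$ is a function of
$W$.

{\it Step 3}: We show that the law of $(\sigma,W)$ is $\Aut(G)$-invariant, although
the sets $\Lambda_n$ and the subsequence were chosen without regard to symmetry.
Fix $t$ and a finite set $S$ with $x\in S\subset\Lambda_n$. In the notation of Step
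1, let $h(s)$ be the field equal to $\tilde u(t)$ on $S$ and to $\tilde u(s)$ on
$\Lambda_n\setminus S$. Then $m_x^n(h(s))$, $0\le s\le t$, is the conditional mean
of $\tilde\sigma_x$ along a filtration, and so it is a bounded martingale. By It\^o's
formula and \eqref{jac}, its quadratic variation is at most $t\,\varepsilon_S^2$,
where $\varepsilon_S^2=\sum_{y\notin S}\tau(x,y)^2$. Hence
\[
\EE\big|m^n_x(u^n(t))-m^n_x(\one_Su^n(t))\big|^2\le t\,\varepsilon_S^2 .
\]
As $n\to\infty$, the functions $m^n_x(\one_Sh)$ of $h\in\mathbb R^S$ converge
boundedly and locally uniformly to the mean $m_x^S(h)$ of $\sigma_x$ under
$\mu_\beta$ tilted by $\exp(\sum_{y\in S}h_y\sigma_y)$. So \eqref{finite} gives
\begin{equation}\label{innov}
\Big\|u_x(t)-\int_0^tm_x^S(u(s))\,ds-W_x(t)\Big\|_{L^2(\Omega)}
\le t^{3/2}\varepsilon_S .
\end{equation}
Define $W^R_x(t)=u_x(t)-\int_0^tm_x^{B_R(x)}(u(s))ds$. The law of $u$ is invariant
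and the map $u\mapsto W^R$ commutes with $\Aut(G)$, so the law of $(u,W^R)$ is
invariant. By \eqref{innov} and Condition (L), $W^R_x(t)\to W_x(t)$ in $L^2(\Omega)$
as $R\to\infty$. Thus the laws of $(u,W)$ and of $(\sigma,W)$ are invariant.

{\it Step 4}: Put $\varphi^R_x(W)=\EE[\sigma_x\mid W_{B_R(x)}]$. By Step 3,
$\varphi^R_{\gamma x}(\gamma W)=\varphi^R_x(W)$ almost surely for each
$\gamma\in\Aut(G)$. We may assume that this holds everywhere. Indeed, choose a Borel
version at one vertex $x$ of each orbit, average it over the finite group of
permutations of $B_R(x)$ induced by the stabiliser of $x$, and transport it along
the orbit. Let $\Phi^R_x=1$ if $\varphi^R_x\ge0$ and $\Phi^R_x=-1$ otherwise, and
let $\Phi_x=\limsup_R\Phi^R_x$. These maps commute with $\Aut(G)$. Since $\sigma$
is a function of $W$, martingale convergence gives $\Phi(W)=\sigma$ almost surely.

It remains to prove \eqref{rate}. Let $\chi(r)=\max(-1,\min(r,1))$. For $T\ge2$,
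\[
\PP\big(\chi(u_x(T))\ne\sigma_x\big)\le e^{-(T-1)^2/(2T)}\le e^{-T/8}.
\]
The variable $\varphi_x^R$ is at least as close to $\sigma_x$ in $L^2(\Omega)$ as
$\chi(\EE[u_x(T)\mid W_{B_R(x)}])$ is. So \eqref{tail}, \eqref{ay} and Theorem
\ref{decay} give
\[
\PP(\Phi^R_x\ne\sigma_x)^{1/2}\le\|\sigma_x-\varphi^R_x\|_{L^2(\Omega)}
\le2e^{-T/16}+2\sqrt T\,\rho^{-R}e^{2T\|\tau\|}.
\]
For large $R$ take $T=R\log\rho/(4\|\tau\|)$. \epf

\begin{rmk}\rm
Equation \eqref{finite} is a case of Eldan's stochastic localisation \cite{eldan},
and its use for factors of iid is due to \cite{nsz}. Inequality \eqref{dss1} was
applied along a flow of this kind in \cite{bd} to prove log-Sobolev inequalities.
The passage from covariance bounds to Lipschitz bounds on Wiener space, as in Step
2, appears in \cite{ms}.
\end{rmk}

\section{Sharpness of the Condition on $\tau$}

The aim of this section is to show that no construction can succeed for
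$\beta>\beta_2$. We use the Edwards--Sokal coupling \cite[Section 1.4]{grim} with
pinned spins. Let $H$ be a finite subgraph of $G$ and let $U^+,U^-$ be disjoint sets
of its vertices. Put $r=1-e^{-2\beta}$. Let $\PP_H^{U^+,U^-}$ be the probability
measure on pairs $(\sigma,\omega)\in\{-1,1\}^{V(H)}\times\{0,1\}^{E(H)}$ with
$\sigma=\pm1$ on $U^\pm$ whose weights are proportional to
\begin{equation}\label{es}
\prod_{e=uv\in E(H)}\big((1-r)\one_{\{\omega_e=0\}}
+r\one_{\{\omega_e=1\}}\one_{\{\sigma_u=\sigma_v\}}\big).
\end{equation}
An edge is open if $\omega_e=1$, and $\lra$ denotes connection by open edges. The
following facts can be read off from \eqref{es}.
\begin{itemize}
\item[(a)] The law of $\sigma$ is $\mu_{H,\beta}$ conditioned on the pinned values.
Given $\sigma$, the edges with equal end spins are open independently with
probability $r$, and the other edges are closed.
\item[(b)] Given $\omega$, the clusters meeting $U^\pm$ have spin $\pm1$, and the
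other clusters have independent uniform spins.
\item[(c)] Let $e=uv$ with $u\in U^\pm$ and $v$ not pinned. Given that $e$ is
closed, the remaining variables have law $\PP_{H-e}^{U^+,U^-}$. Given that $e$ is
open, they have this law with $v$ added to $U^\pm$.
\end{itemize}
Put
\[
\kappa=\frac{1-e^{-2\beta}}{1+e^{2\beta D}} .
\]
An unpinned spin takes each value with probability at least $(1+e^{2\beta D})^{-1}$.
So by (a), both outcomes in (c) have probability at least $\kappa$.

We first estimate how much one spin can affect a connection between two other
vertices. For Bernoulli percolation, a three-point inequality of this type is due
to Gladkov \cite{glad}. For the FK--Ising model in zero field, a three-point bound
is proved in \cite[Section 2.1]{scal} by a stopped exploration and a covariance
inequality. Our argument is of the same kind, but we need a truncated version with
pinned spins.

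\begin{thm}\label{three}
Let $\PP=\PP_H^{U,\emptyset}$, where $U$ may be empty, and let $v,y,z\in V(H)$.
Put $m=\EE\sigma_v$ and $A=\{\sigma_y=-1,\ y\lra z\}$. Then for every $\eta>0$,
\begin{equation}\label{threeeq}
0\le\EE\big[\one_A(m-\sigma_v)\big]\le
\eta\,\PP(A)+\frac3{\kappa\eta}\,\tau(v,z)\Cov(\sigma_v,\sigma_y).
\end{equation}
\end{thm}
\pf By (a), $\PP(A\mid\sigma)$ is a decreasing function of $\sigma$, so the lower
bound follows from FKG. If $y\in U$, all terms vanish. Assume that $y\notin U$.

{\it Step 1}: We claim that under any measure $\PP_{H'}^{U^+,U^-}$, with $H'$ a
finite subgraph of $G$,
\begin{equation}\label{cov}
-\Cov(\one_{\{z\lra U^-\}},\sigma_v)\le\tau(v,z).
\end{equation}
Write $\sigma_z=\one_{\{z\lra U^+\}}-\one_{\{z\lra U^-\}}
+\sigma_z\one_{\{z\not\lra U^+\cup U^-\}}$. By (a), the conditional mean of the first
term given $\sigma$ is increasing, so its covariance with $\sigma_v$ is
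nonnegative. By (b), the covariance of the third term with $\sigma_v$ is the
probability that $z\lra v$ and $z\not\lra U^+\cup U^-$. Hence the left side of
\eqref{cov} is at most $\Cov(\sigma_z,\sigma_v)$, and \eqref{dss1} applies.

{\it Step 2}: Let $\QQ=\PP(\,\cdot\mid\sigma_y=-1)=\PP_H^{U,\{y\}}$, and let $K$ be
the cluster of $y$. We explore $K$ under $\QQ$. Start from $K_0=\{y\}$. At each step
reveal the first unexamined edge, in a fixed order, from $K_j$ to a vertex outside
$K_j\cup U$, and add this vertex if the edge is open. Edges between $K_j$ and $U$
are necessarily closed. So the exploration ends at a bounded time $J$ with $K_J=K$.
Let $(\mathcal G_j)$ be its filtration. By (c), the conditional law given
$\mathcal G_j$ is $\PP_{H_j}^{U,K_j}$, where $H_j$ is $H$ without the examined
edges.

Given $\mathcal G_J$, the spins off $K$ form the Ising model on $H-K$ pinned to $1$
on $U$. The Griffiths inequalities therefore give, for every vertex $w$,
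\begin{equation}\label{end}
\EE\sigma_w-\QQ[\sigma_w\mid\mathcal G_J]\ge\one_{\{w\in K\}}.
\end{equation}
In particular $N_j=m-\QQ[\sigma_v\mid\mathcal G_j]$ is a nonnegative martingale.
Each outcome of a step has probability at least $\kappa$, so
$N_{j+1}\le N_j/\kappa$. By \eqref{dss2} we have $N_0\le2\tau(v,y)$. By \eqref{end}
with $w=z$ and \eqref{dss2}, we have
$\QQ(z\in K)\le\EE\sigma_z-\QQ[\sigma_z]\le2\tau(y,z)$. Thus
\begin{equation}\label{start}
N_0\,\QQ(z\in K)\le4\tau(v,y)\tau(y,z)\le4\tau(v,z).
\end{equation}

{\it Step 3}: Let $T$ be the first $j$ with $N_j\ge\kappa\eta$, and let $T=J$ if
there is none. Then $\QQ(N_T\ge\kappa\eta)\le N_0/(\kappa\eta)$, and
\[
\QQ\big[\one_{\{z\in K\}}(m-\sigma_v)\mid\mathcal G_T\big]
=N_T\,\QQ(z\in K\mid\mathcal G_T)
-\Cov_\QQ(\one_{\{z\in K\}},\sigma_v\mid\mathcal G_T).
\]
If $N_T<\kappa\eta$, the exploration is complete and the covariance is zero.
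Otherwise we use \eqref{cov} with $U^-=K_T$. This gives
\[
\QQ\big[\one_{\{z\in K\}}(m-\sigma_v)\big]
\le\QQ\big[\one_{\{z\in K\}}N_T\big]+\frac{N_0}{\kappa\eta}\,\tau(v,z).
\]
If $N_0<\kappa\eta$, then $N_T\le\eta$, and the first term on the right is at most
$\eta\,\QQ(z\in K)$. If $N_0\ge\kappa\eta$, then $T=0$, and by \eqref{start} this
term is at most $4\tau(v,z)N_0/(\kappa\eta)$. In both cases
\[
\QQ\big[\one_{\{z\in K\}}(m-\sigma_v)\big]
\le\eta\,\QQ(z\in K)+\frac{5N_0}{\kappa\eta}\,\tau(v,z).
\]
Multiply by $\PP(\sigma_y=-1)$ and note that
$N_0\,\PP(\sigma_y=-1)=\frac12\Cov(\sigma_v,\sigma_y)$. \epf

Simon's inequality bounds $\tau$ from above by a convolution. The next theorem
bounds it from below by one. It may be compared with the inequality of Aizenman and
Graham \cite{ag}, which involves a single temperature and the derivative of
$\tau_\beta$ in $\beta$. In the proof we run an exploration at one temperature and
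follow conditional expectations at another. Comparisons of this kind were used for
percolation by Vanneuville \cite{van}.

\begin{thm}\label{reverse}
Let $0<\beta'<\beta$, let $\Lambda\subset V$ be finite, and write
$\tau'=\tau_{\Lambda,\beta'}$. Put
\[
b_\Lambda=\max_{v\in\Lambda}\sum_{z\in\Lambda}\tau'(v,z)\tau(v,z),
\qquad C=144\,e^{4\beta}/\kappa .
\]
Then for all $x\in\Lambda$ and $y\in V$,
\begin{equation}\label{reveq}
\sum_{z\in\Lambda}\tau'(x,z)\tau(z,y)
\le\frac{C}{(\beta-\beta')^2}\,b_\Lambda\,\tau(x,y).
\end{equation}
\end{thm}
\pf Fix a finite set $H\supset\Lambda\cup\{y\}$. A \emph{state} is a pair $s=(U,F)$
with $U\subset\Lambda$ and $F\subset E(\Lambda)$. Let $\PP_s=\PP_{H-F}^{U,\emptyset}$.
Let $\PP'_s$ be the corresponding measure on the graph $\Lambda-F$ at inverse
temperature $\beta'$. For a fixed $z\in\Lambda$, define the nonnegative functions
\[
X(s)=\EE'_s\sigma_z,\qquad Y(s)=\EE_s\sigma_y,\qquad
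Z(s)=\PP_s(\sigma_y=-1,\ y\lra z).
\]
Note that $Y$ does not depend on $z$.

{\it Step 1}: We compute the effect of pinning one more vertex. Let $s_0=(U,F)$ and
$s_1=(U\cup\{v\},F)$, where $v\in\Lambda\setminus U$. Put
\[
\Delta X=X(s_1)-X(s_0),\qquad\Delta Y=Y(s_1)-Y(s_0),\qquad\Delta Z=Z(s_0)-Z(s_1).
\]
The density of $\PP_{s_1}$ with respect to $\PP_{s_0}$ is $(1+\sigma_v)/(1+m)$,
where $m=\EE_{s_0}\sigma_v\ge0$. Hence, with $A$ as in Theorem \ref{three},
\[
\Delta Y=\frac{\Cov_{s_0}(\sigma_v,\sigma_y)}{1+m},\qquad
\Delta Z=\frac{\EE_{s_0}[\one_A(m-\sigma_v)]}{1+m},
\]
and $\Delta X$ is given by the same formula as $\Delta Y$, with $z$ and $\PP'_{s_0}$
in place of $y$ and $\PP_{s_0}$. By \eqref{dss1} and \eqref{threeeq}, for every
$\eta>0$,
\begin{equation}\label{incr}
0\le\Delta X\le\tau'(v,z),\qquad\Delta Y\ge0,\qquad
0\le\Delta Z\le\eta Z(s_0)+\frac3{\kappa\eta}\,\tau(v,z)\Delta Y.
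\end{equation}

{\it Step 2}: We define a Markov chain of states, started at
$s_*=(\{x\},\emptyset)$. At the state $s=(U,F)$, take the first edge
$e=uv\in E(\Lambda)\setminus F$ with $u\in U$ and $v\notin U$, and stop if there is
none. Put $s_0=(U,F\cup\{e\})$ and $s_1=(U\cup\{v\},F\cup\{e\})$. The probabilities
that $e$ is open under $\PP_s$ and under $\PP'_s$ are
\[
p=(1-e^{-2\beta})\,\PP_s(\sigma_v=1),\qquad
p'=(1-e^{-2\beta'})\,\PP'_s(\sigma_v=1).
\]
The chain moves to $s_1$ with probability $q=(p+p')/2$, and to $s_0$ otherwise. Its
law does not depend on $z$. By the Griffiths inequalities,
$\PP_s(\sigma_v=1)\ge\PP'_s(\sigma_v=1)\ge\frac12$. Therefore
\begin{equation}\label{gap}
p-q=q-p'\ge\tfrac14(e^{-2\beta'}-e^{-2\beta})\ge\delta,
\qquad\delta:=\tfrac12e^{-2\beta}(\beta-\beta')\le1 .
\end{equation}
By (c),
\begin{equation}\label{mix}
X(s)=X(s_0)+p'\Delta X,\qquad Y(s)=Y(s_0)+p\Delta Y,\qquad Z(s)=Z(s_0)-p\Delta Z.
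\end{equation}
For the last identity, note that an open path of minus spins cannot use $e$,
because $\sigma_u=1$.

{\it Step 3}: We estimate the drifts of $Y$ and of the product $XZ$ along the chain.
By \eqref{gap} and \eqref{mix},
\begin{equation}\label{driftY}
qY(s_1)+(1-q)Y(s_0)-Y(s)=-(p-q)\Delta Y\le-\delta\,\Delta Y .
\end{equation}
Using also \eqref{incr} with $\eta=\delta$, we get
\begin{align}
&q(XZ)(s_1)+(1-q)(XZ)(s_0)-(XZ)(s)\nonumber\\
&\qquad=(p-q)X(s_0)\Delta Z+\Delta X\big[(q-p')Z(s_0)-(q-pp')\Delta Z\big]\nonumber\\
&\qquad\ge\Delta X\big[\delta Z(s_0)-\Delta Z\big]
\ \ge\ -\frac3{\kappa\delta}\,\tau'(v,z)\tau(v,z)\,\Delta Y.\label{driftXZ}
\end{align}

The chain stops after at most $|E(\Lambda)|$ steps. At its final state $(U,F)$ we
have $XZ=0$. Indeed, if $z\in U$ then $Z=0$. If $z\notin U$, then no path in
$\Lambda-F$ joins $z$ to $U$, and $X=0$ by spin-flip symmetry.

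Let $v_j$ and $\Delta Y_j$ be the values of $v$ and $\Delta Y$ at step $j$, and let
$\mathbf E$ denote expectation for the chain. Summing \eqref{driftY} and
\eqref{driftXZ} along the chain gives
\[
\mathbf E\sum_j\Delta Y_j\le\frac{Y(s_*)}\delta,\qquad
(XZ)(s_*)\le\frac3{\kappa\delta}\,
\mathbf E\sum_j\tau'(v_j,z)\tau(v_j,z)\,\Delta Y_j .
\]
Here $X(s_*)=\tau'(x,z)$ and $Y(s_*)=\tau_{H,\beta}(x,y)\le\tau(x,y)$. We now write
$Z_z$ for $Z$ and sum over $z$. Since $v_j$ and $\Delta Y_j$ do not depend on $z$,
\begin{equation}\label{almost}
\sum_{z\in\Lambda}\tau'(x,z)Z_z(s_*)\le\frac3{\kappa\delta^2}\,b_\Lambda\,\tau(x,y).
\end{equation}

{\it Step 4}: We remove the pinning at $x$. Apply \eqref{incr} with
$s_0=(\emptyset,\emptyset)$, $v=x$ and $\eta=\frac12$. Then $s_1=s_*$ and
$\Delta Y=\tau_{H,\beta}(x,y)$, and by (b), $Z_z(s_0)=\frac12\tau_{H,\beta}(z,y)$.
Rearranging,
\[
\tau_{H,\beta}(z,y)\le4Z_z(s_*)+\frac{24}\kappa\,\tau(x,z)\tau(x,y).
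\]
Multiply by $\tau'(x,z)$ and sum over $z\in\Lambda$. By \eqref{almost} and
$\delta\le1$, the result is at most $36\kappa^{-1}\delta^{-2}b_\Lambda\tau(x,y)$.
This is the right side of \eqref{reveq}. Let $H\uparrow V$. \epf

We now use the symmetry of the graph. Condition (U) gives the mass transport
principle \cite[Section 8.2]{lp}: if $o_1,\dots,o_L$ represent the orbits, there are
weights $\alpha_i>0$ such that
\begin{equation}\label{mtp}
\sum_i\alpha_i\sum_{z\in V}f(o_i,z)=\sum_i\alpha_i\sum_{z\in V}f(z,o_i)
\end{equation}
for every $f:V\times V\to[0,\infty]$ invariant under the diagonal action of
$\Gamma$.

\begin{thm}\label{nonexist}
Assume Condition (U) and let $\beta>\beta_2$. Let $(\sigma,\sigma')$ be a
$\Gamma$-invariant coupling of $\mu_\beta$ with a $\Gamma$-factor of iid. Then, with
$C$ as in Theorem \ref{reverse},
\begin{equation}\label{far}
\max_{x\in V}\PP(\sigma_x\ne\sigma'_x)\ge\frac{(\beta-\beta_2)^2}{16\,C}.
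\end{equation}
In particular $\mu_\beta$ is not a $\Gamma$-factor of iid. Moreover
$\sum_z\tau(x,z)^2=\infty$ for every $x\in V$.
\end{thm}
\pf Take $\beta'=(\beta+\beta_2)/2$ in Theorem \ref{reverse} and put
$C_*=4C(\beta-\beta_2)^{-2}$.

{\it Step 1}: By \eqref{reveq}, the strictly positive function $h=\tau(\cdot,y)$ on
$\Lambda$ satisfies $\tau'h\le C_*b_\Lambda h$. The matrix $\tau'$ is symmetric with
nonnegative entries, so the Schur test gives $\|\tau'\|\le C_*b_\Lambda$. As
$\Lambda\uparrow V$, the norm $\|\tau'\|$ increases to $\|\tau_{\beta'}\|=\infty$.
Hence
\begin{equation}\label{div}
b_\Lambda\to\infty .
\end{equation}
Since $b_\Lambda\le\max_i\sum_z\tau(o_i,z)^2$, one of these sums is infinite. As
$\tau(x,z)\ge\tau(x,o_i)\tau(o_i,z)$, the last assertion of the theorem follows.

{\it Step 2}: Let $x\in\Lambda$ attain the maximum in the definition of $b_\Lambda$.
Put
\[
g(z)=\frac{\tau'(x,z)}{b_\Lambda}\,\one_\Lambda(z),\qquad M=\sum_zg(z)\sigma_z .
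\]
Then $\EE[\sigma_xM]=\sum_zg(z)\tau(x,z)=1$. Also $\sum_zg(z)^2\le1/b_\Lambda$,
because $\tau'\le\tau$. By \eqref{reveq},
\[
\EE M^2=\sum_yg(y)\sum_zg(z)\tau(z,y)\le C_*\sum_yg(y)\tau(x,y)=C_* .
\]
Let $\Lambda\uparrow V$ along a sequence for which $x$ stays in one orbit, and use
$\Gamma$ to move $x$ to the representative $o$ of that orbit. By \eqref{div}, we
obtain finitely supported functions $g_n$ such that $M_n=\sum_zg_n(z)\sigma_z$
satisfies
\begin{equation}\label{est}
\EE[\sigma_oM_n]=1,\qquad\EE M_n^2\le C_*,\qquad\|g_n\|_{\ell^2}\to0 .
\end{equation}

{\it Step 3}: We finish with Sly's argument \cite[Theorem 3.1]{lyons}, using $M_n$ in
place of sums over spheres. Suppose that $\sigma'$ has the law of $\Phi(\xi)$. Given
$(\sigma,\sigma')$, sample $\xi$ from its conditional law given $\Phi(\xi)=\sigma'$.
The triple $(\sigma,\sigma',\xi)$ is $\Gamma$-invariant. Fix $R$ and put
\[
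\psi_w=\EE[\sigma'_w\mid\xi_{B_R(w)}],\qquad f(w,z)=\Cov(\psi_w,\sigma_z)^2 .
\]
Then $f$ is diagonally invariant. Partition $V$ into $n_R=\max_w|B_{2R}(w)|$ classes
so that distinct vertices of a class are at distance more than $2R$. Within a class
the variables $\psi_w$ are independent and have variance at most $1$. Bessel's
inequality gives $\sum_wf(w,z)\le n_R$ for every $z$. By \eqref{mtp},
$\sum_zf(o,z)<\infty$. Since $\EE\sigma_z=0$, it follows that
\[
|\EE[\psi_oM_n]|\le\|g_n\|_{\ell^2}\Big(\sum_zf(o,z)\Big)^{1/2}\to0 .
\]
So by \eqref{est},
\[
1=\lim_n\EE[(\sigma_o-\psi_o)M_n]\le C_*^{1/2}\,\|\sigma_o-\psi_o\|_{L^2}.
\]
As $R\to\infty$ we have $\psi_o\to\sigma_o'$ in $L^2$. Hence
$1\le4C_*\PP(\sigma_o\ne\sigma'_o)$, which is \eqref{far}. If $\mu_\beta$ were a
$\Gamma$-factor of iid, the coupling $\sigma'=\sigma$ would contradict this. \epf

For $\beta<\beta_2$ Condition (L) holds, and the rows of $\tau_\beta$ are square
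summable. Theorems \ref{exist} and \ref{nonexist} therefore give our main result.

\begin{thm}\label{main}
Let $G$ be an infinite connected graph of bounded degree, and let $\Gamma$ satisfy
Condition (U).
\begin{itemize}
\item[(i)] If $\beta<\beta_2$, then $\mu_\beta$ is a $\Gamma$-factor of iid, and the
factor map is approximated by local rules at the exponential rate \eqref{rate}.
\item[(ii)] If $\beta>\beta_2$, then $\mu_\beta$ is not a $\Gamma$-factor of iid, and
every $\Gamma$-invariant coupling of $\mu_\beta$ with such a factor satisfies
\eqref{far}.
\item[(iii)] For any vertex $x$,
$\beta_2=\sup\{\beta>0:\ \sum_z\tau_\beta(x,z)^2<\infty\}$.
\end{itemize}
In particular the threshold is the same for all groups $\Gamma$ satisfying
Condition (U).
\end{thm}

\begin{rmk}\rm
Put $\theta=\tanh\beta$. On the $k$-regular tree $\mathbb T_k$ we have
$\tau_\beta(x,y)=\theta^{\dist(x,y)}$, and (iii) gives the known threshold
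$(k-1)\theta^2=1$. On the Cayley graph of the free product of $k\ge2$ copies of
$\mathbb Z/3\mathbb Z$, in which $k$ triangles meet at each vertex, we have
$\tau_\beta(x,y)=\lambda^{\dist(x,y)}$ with
$\lambda=(\theta+\theta^2)/(1+\theta^3)$. There the threshold is
$(2k-2)\lambda^2=1$.

In general $\tau_\beta\le\sum_n\theta^n\mathsf A^n$, where $\mathsf A$ is the
adjacency matrix \cite{fisher}, so $\tanh\beta_2\ge1/\|\mathsf A\|$. On
$\mathbb T_k\times\mathbb Z^d$ this shows that $\mu_\beta$ is a factor of iid when
$\theta<(2\sqrt{k-1}+2d)^{-1}$. The Gibbs measure is not unique when
$\theta>(k-1)^{-1}$, by comparison with the tree. So for large $k$ the threshold lies
strictly inside the non-uniqueness phase.
\end{rmk}

\begin{rmk}\rm
Unimodularity cannot be dropped from (ii). Let $\Gamma$ be the group of automorphisms
of $\mathbb T_k$, $k\ge3$, that fix an end. The measure $\mu_\beta$ is obtained by
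giving independent signs to the clusters of Bernoulli bond percolation with
parameter $\theta<1$. Each cluster has a unique vertex nearest to the end, and the
label of this vertex can supply the sign. So $\mu_\beta$ is a $\Gamma$-factor of iid
for every $\beta$.
\end{rmk}

\begin{rmk}\rm
Theorem \ref{main} says nothing about $\beta=\beta_2$. On regular trees
$\mu_{\beta_2}$ is a factor of iid by \cite{openai}, and our argument does not recover
this endpoint. It would be interesting to know whether the same is true on every
nonamenable Cayley graph.
\end{rmk}

\end{document}
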